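\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vm}{V^{\max}}
\newcommand{\poly}{\mathrm{poly}}

\title{Market Equilibrium for a Fixed Number of Agents:\\ Optimal Approximation and a Hardness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Fisher markets with a fixed number $n$ of agents and arbitrarily many items. For constrained piecewise linear concave (PLC) utilities, Garg, Tao, and V\'egh (SODA 2022) compute a $\sigma$-approximate equilibrium by solving $O((n/\sigma^2)^n)$ linear programs. We show that $\tilde O(\sigma^{-(n-2)/2})$ convex programs suffice for fixed $n$. The algorithm applies to all regular concave utilities, and the approximate equilibrium it finds is thrifty. The exponent $(n-2)/2$ is optimal for concave utilities given by first-order oracles, even for randomized algorithms.

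We also determine when exact computation is tractable. For two agents with constrained PLC utilities, an exact equilibrium can be found in polynomial time. For three agents with explicitly given monotone PLC utilities, the problem is PPAD-hard. Hence the question of Devanur and Kannan (FOCS 2008), whether PLC markets with constantly many agents can be solved in polynomial time, has a negative answer unless all of PPAD can be solved in polynomial time.
\end{abstract}

\section{Introduction}

In a Fisher market, agents spend fixed budgets on divisible items. An equilibrium consists of prices at which every agent can be given a best affordable bundle and the market clears. Finding one is PPAD-hard even for simple non-linear utilities \cite{CT09}. However, many allocation problems involve a large number of items and only a few participants, and the known hardness results do not apply to them. This paper is about the complexity of that case. Our computational results concern the following class of utilities from \cite{GTV}.

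\begin{defi}\label{def:cplc}
A function $u:\R^m_+\to\R\cup\{-\infty\}$ is \emph{constrained PLC} if it is the value of a linear program
\[
u(x)=\max_{\xi}\{c^\top x+c'^\top \xi:\ Ax+B\xi\le b\}
\]
with rational data, where an infeasible program has value $-\infty$.
\end{defi}

The basic special case is that of \emph{PLC utilities}: minima of explicitly listed affine functions with nonnegative coefficients. Devanur and Kannan \cite{DK} gave exact polynomial-time algorithms for PLC utilities when the number of items is fixed, and for \emph{separable} PLC utilities when the number of agents is fixed. They asked whether separability can be dropped. Garg, Mehta, Vazirani, and Yazdanbod \cite{GMVY} gave a positive answer for Leontief utilities. For general constrained PLC utilities, Garg, Tao, and V\'egh \cite{GTV} showed that a $\sigma$-approximate equilibrium can be found by solving $O((n/\sigma^2)^n)$ linear programs. As far as we know, this is the best previous bound, and no lower bound was known for fixed $n$.

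\subsection{Our contributions}

Our main result is that the right dependence on the accuracy is $\sigma^{-(n-2)/2}$. For $\sigma\le 1/n$, we find an equilibrium with error $\sigma$ in money and error $\lambda$ in utility by solving
\[
O\bigl(nM^{n-2}\log M\bigr)\ \text{ convex programs, where }\ M=O\Bigl(\sqrt{n/\sigma}\,\log\frac1{\sigma\lambda}\Bigr)
\]
(Theorem~\ref{thm:main}). The restriction on $\sigma$ is natural, since the money error is measured against the sum of all budgets. For three agents and $\lambda=\sigma$, the number of programs drops from $O(\sigma^{-6})$ to $O(\sigma^{-1/2}\log^2(1/\sigma))$. For constrained PLC utilities, these are linear and convex quadratic programs of polynomial size. The theorem strengthens that of \cite{GTV} in three further ways: it covers all regular concave utilities, the dependence on $\lambda$ is polylogarithmic, and the output is \emph{thrifty}, meaning that no agent pays noticeably more than the cost of her cheapest optimal bundle.

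The algorithm follows Negishi's approach \cite{Negishi}. Maximizing a weighted sum of the utilities gives an allocation and supporting prices, and one looks for weights at which the agents' spending is proportional to their budgets. This is a search in dimension $n-1$, but spending may be a discontinuous function of the weights. We parametrize the Pareto frontier by a least squares problem, and show that \emph{averaging} the solutions at the corners of a grid cell of width $h$ causes an error of only $O(h^2)$. Thus $h\approx\sqrt\sigma$ is fine enough. Bisection on the grid saves one more dimension.

We then prove that $\Omega(\sigma^{-(n-2)/2})$ value and supergradient queries are necessary for every fixed $n\ge3$ (Theorem~\ref{thm:query-lower}). Our algorithm matches this up to logarithmic factors in the same model (Theorem~\ref{thm:query-upper}).

For explicitly given utilities, we obtain a dichotomy. With two agents, an exact thrifty equilibrium is computable in polynomial time (Theorem~\ref{thm:two}). With three agents and PLC utilities, it is PPAD-hard to compute an equilibrium, even with exponentially small error allowed (Theorem~\ref{thm:ppad}). This also holds for exchange markets, the setting of \cite{DK}.

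Both lower bounds come from one construction. A rich agent forces the prices of $d$ ``output'' items to be a prescribed function $F$ of the prices of $d$ ``input'' items. The budget constraints of $d$ poor agents then force the input to be a fixed point of $F$.

The exact exponent is established in the oracle model only. For explicit PLC utilities, we rule out a polynomial dependence on $\log(1/\sigma)$, assuming PPAD is hard, but we do not prove that the exponent of $1/\sigma$ must grow with $n$.

\subsection{Related work}

Echenique and Wierman \cite{EW} used Negishi's approach to approximate equilibria for a fixed number of agents with suitably well-behaved utilities. Matching markets with a fixed number of agents are solved in \cite{AKT}. Recent work gives strong inapproximability results for separable PLC utilities \cite{DFHM1,DFHM2} and for matching markets \cite{BLXZ,LTY}; there the number of agents is unbounded.

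We borrow several ideas. Obtaining a quadratic error by projecting a grid onto a convex set goes back to Dudley \cite{Dudley}. Bisection for fixed points and its optimality were studied by Hirsch, Papadimitriou, and Vavasis \cite{HPV} and Chen and Deng \cite{CD}. Our query lower bound reduces from the theorem of Chen and Teng \cite{CT07}. Our dichotomy parallels the one for low rank bimatrix games, where rank one is solved by binary search \cite{AGMS} and rank three is PPAD-hard \cite{Mehta}. From Mehta \cite{Mehta} we take both the hardness of two-dimensional piecewise linear fixed points and the idea of evaluating a circuit by a linear program with suitably scaled costs.

\paragraph{Overview} Section~\ref{sec:model} gives the definitions. Section~\ref{sec:alg} presents the approximation algorithm, and Section~\ref{sec:two} the exact algorithm for two agents. Section~\ref{sec:lower} proves the two lower bounds.

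\section{Models and definitions}\label{sec:model}

There are $n\ge2$ agents and $m$ items, each in unit supply. Agent $i$ has a budget $w_i>0$ and a utility function $u_i:\R^m_+\to\R\cup\{-\infty\}$. Let $W=\sum_iw_i$. An \emph{allocation} is a tuple of bundles $x_i\in\R^m_+$ with $\sum_ix_i\le\one$.

We use the definitions of \cite{GTV}. A utility $u_i$ is \emph{regular} if it is concave, $u_i(0)=0$, the set on which it is finite is closed, and it is Lipschitz on that set. This includes all constrained PLC utilities with $u_i(0)=0$. All utilities in this paper are regular, and scaled so that
\[
\Vm_i:=\max_{y\in[0,1]^m}u_i(y)\le1 .
\]
For prices $p\in\R^m_+$, let $V_i(p)=\sup\{u_i(y):y\ge0,\ p^\top y\le w_i\}$. A bundle attaining this supremum is \emph{optimal}. Let $C_i(p)$ be the infimum of the costs of optimal bundles, with $C_i(p)=w_i$ if there are none. By concavity, an optimal bundle of cost less than $w_i$ maximizes $u_i$ over all of $\R^m_+$.

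\begin{defi}\label{def:eq}
An allocation $x$ and prices $p$ form a \emph{$(\sigma,\lambda)$-approximate equilibrium} if
\[
u_i(x_i)\ge V_i(p)-\lambda\ \ \forall i,\qquad p^\top x_i\le w_i+\sigma W\ \ \forall i,\qquad p^\top\Bigl(\one-\sum_ix_i\Bigr)\le\sigma W .
\]
It is \emph{thrifty} if also $p^\top x_i\le C_i(p)+\sigma W$ for all $i$. We say \emph{$\sigma$-approximate} if $\lambda=\sigma$, and \emph{exact} if $\lambda=\sigma=0$.
\end{defi}

In the \emph{first-order oracle model}, the utilities are finite and nondecreasing on $\R^m_+$. A query $(i,y)$ returns $u_i(y)$ and a supergradient of $u_i$ at $y$, and only queries are counted.

For $\alpha\in\R^n_{>0}$, the \emph{welfare program} maximizes $\sum_i\alpha_iu_i(x_i)$ over allocations. Since $x=0$ satisfies the supply constraints strictly, Lagrange multipliers exist. That is, there is $p\ge0$ such that every optimal $x$ satisfies
\begin{equation}\label{eq:kkt}
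x_i\in\arg\max_{y\ge0}\ \bigl\{\alpha_iu_i(y)-p^\top y\bigr\}\quad\forall i,\qquad p^\top\Bigl(\one-\sum_ix_i\Bigr)=0 .
\end{equation}
For constrained PLC utilities, $x$ and $p$ are found by linear programming.

\section{Approximate Fisher equilibrium for fixed number of agents}\label{sec:alg}

Scale the budgets so that $W=1$. Fix $\sigma\in(0,1/n]$ and $\lambda\in(0,1]$, and let $a_i=\Vm_i+\lambda$.

\subsection{Sampling the Pareto frontier}

For $t\in\R^n_{>0}$, consider the convex program
\begin{equation}\label{eq:P}
\min\ \frac12\sum_it_i(a_i-v_i)^2\quad\text{s.t.}\quad v_i\le u_i(x_i)\ \ \forall i,\qquad x\text{ is an allocation}.
\end{equation}
The next definition lists what we need from its solution. The tolerance $\zeta$ is used only in Section~\ref{sec:oracle}.

\begin{defi}
A \emph{$\zeta$-sample at $t$} is a tuple $(x,p,v,s)$ such that, with $r_i=a_i-v_i$ and $\alpha_i=t_ir_i$:
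\begin{enumerate}[(a),itemsep=0pt]
\item $x$ is an allocation, $u_i(x_i)\ge v_i-\zeta$, and $0\le v_i\le\Vm_i$ for all $i$;
\item $\alpha_iu_i(y)-p^\top y\le\alpha_iv_i-s_i$ for all $i$ and all $y\in\R^m_+$;
\item $p\ge0$, $s\ge0$, and $\sum_is_i=\sum_jp_j$.
\end{enumerate}
The \emph{charge} of agent $i$ is $g_i=s_i+\lambda\alpha_i$, and the total charge is $G=\sum_ig_i$.
\end{defi}

The term $\lambda\alpha_i$ lets a nearly satiated agent account for her budget without spending it.

\begin{lemma}\label{lem:sample}
Let $(x,v)$ be optimal for \eqref{eq:P}. Then $x$ solves the welfare program for the weights $\alpha_i=t_i(a_i-v_i)$. If $p$ is as in \eqref{eq:kkt} and $s_i=p^\top x_i$, then $(x,p,v,s)$ is a $0$-sample. Moreover, every $\zeta$-sample satisfies
\begin{equation}\label{eq:bounds}
\lambda^2t_i\le\lambda\alpha_i\le g_i\le4t_i\qquad\text{and}\qquad\alpha_ir_i\le G .
\end{equation}
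\end{lemma}
\begin{proof}
Since $u_i(x_i)\le\Vm_i<a_i$, optimality gives $v_i=u_i(x_i)$. Also $v_i\ge0$, as otherwise replacing $x_i$ by $0$ would improve the objective. The feasible vectors $v$ form a convex set, so by first-order optimality $v$ maximizes $\alpha^\top v$ over it. Thus $x$ solves the welfare program, and (b) and (c) follow from \eqref{eq:kkt}.

In any sample, $\lambda\le r_i\le2$. Taking $y=0$ in (b) gives $s_i\le\alpha_i$, and the first chain in \eqref{eq:bounds} follows. Taking $y\in[0,1]^m$ with $u_i(y)=\Vm_i$ gives $\alpha_i(\Vm_i-v_i)\le\sum_jp_j=\sum_ks_k$. Adding $\lambda\alpha_i$ to both sides shows $\alpha_ir_i\le G$.
\end{proof}

We say that $t$ and $t'$ are \emph{$h$-close} if $|t_i-t'_i|\le h\min\{t_i,t'_i\}$ for all $i$. Samples at close points may have very different prices and allocations. The following quantity is nevertheless of second order.

\begin{lemma}\label{lem:second}
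Let $h\le1$. Any two $\zeta$-samples at $h$-close points $t$ and $t'$ satisfy
\[
\sum_i|\alpha_i-\alpha'_i|\,|v_i-v'_i|\le4nh^2G'+3Z,\qquad\text{where }Z=\zeta(G+G')/\lambda .
\]
\end{lemma}
\begin{proof}
Apply (b) for the first sample with $y=x'_i$, and sum over $i$. Using (a), (c), and \eqref{eq:bounds}, we get $\alpha^\top(r-r')=\alpha^\top(v'-v)\le\zeta\sum_i\alpha_i\le\zeta G/\lambda$. Adding the symmetric inequality gives $(\alpha-\alpha')^\top(r-r')\le Z$. Now write $\alpha_i-\alpha'_i=t_i(r_i-r'_i)+(t_i-t'_i)r'_i$, and let
\[
\Delta=\sum_it_i(r_i-r'_i)^2,\qquad X=\sum_i|t_i-t'_i|\,r'_i\,|r_i-r'_i| .
\]
Then $\Delta-X\le Z$, and the sum to be bounded is at most $\Delta+X$. By the AM--GM inequality, $t_i\le2t'_i$, and \eqref{eq:bounds},
\[
X\le\frac\Delta2+\frac{h^2}2\sum_it_i(r'_i)^2\le\frac\Delta2+nh^2G' .
\]
Hence $\Delta\le2nh^2G'+2Z$, and $\Delta+X\le4nh^2G'+3Z$.
\end{proof}

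\subsection{Averaging the samples}

Let $\omega_i=w_i+\sigma/2$. We aim for charges proportional to $\omega$. The extra $\sigma/2$ will absorb the averaging error, so that it does not affect the utility guarantee.

\begin{lemma}\label{lem:average}
Let $h^2\le\sigma/(12n)$ and $\zeta\le\sigma\lambda/24$. Consider finitely many $\zeta$-samples at pairwise $h$-close points, and let bars denote averages with respect to convex coefficients $\theta_k$. If $\bar g=\mu\,\omega$ for some $\mu>0$, then $(\bar x,\bar p/\mu)$ is a $(\sigma,\lambda+\zeta)$-approximate thrifty equilibrium.
\end{lemma}
\begin{proof}
Dividing $t$, $p$, and $s$ by $\mu$ turns samples into samples. So assume $\mu=1$; then $\bar G=1+n\sigma/2\le3/2$. Define
\[
\gamma_i=\sum_k\theta_k\alpha^k_iv^k_i-\bar\alpha_i\bar v_i=\frac12\sum_{k,l}\theta_k\theta_l(\alpha^k_i-\alpha^l_i)(v^k_i-v^l_i),\qquad E_i=|\gamma_i|+\zeta\bar\alpha_i,\qquad E=\sum_iE_i .
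\]
By Lemma~\ref{lem:second} and \eqref{eq:bounds}, $E\le(2nh^2+4\zeta/\lambda)\bar G\le\sigma/2$. Averaging (b) gives
\begin{equation}\label{eq:avg}
\bar\alpha_iu_i(y)-\bar p^\top y\le\bar\alpha_i\bar v_i-\bar s_i+\gamma_i\qquad\forall y\in\R^m_+ .
\end{equation}

\emph{Market clearing and budgets.} By concavity, $u_i(\bar x_i)\ge\bar v_i-\zeta$. So \eqref{eq:avg} with $y=\bar x_i$ gives $\bar p^\top\bar x_i\ge\bar s_i-E_i$ for every $i$. Since $\sum_i\bar s_i=\sum_j\bar p_j$ and $\bar x$ is an allocation, the unsold items are worth at most $E$, and
\begin{equation}\label{eq:spend}
\bar p^\top\bar x_i\le\bar s_i+E-E_i\le\bar g_i+E\le w_i+\sigma .
\end{equation}

\emph{Utilities.} If $\bar p^\top y\le w_i$, then \eqref{eq:avg} and $\bar s_i=w_i+\sigma/2-\lambda\bar\alpha_i$ give
\[
\bar\alpha_i(u_i(y)-\bar v_i)\le\lambda\bar\alpha_i-\sigma/2+\gamma_i\le\lambda\bar\alpha_i .
\]
Hence $V_i(\bar p)\le\bar v_i+\lambda\le u_i(\bar x_i)+\lambda+\zeta$.

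\emph{Thriftiness.} If $C_i(\bar p)=w_i$, we are done by \eqref{eq:spend}. Otherwise, take any optimal bundle $y$ of cost less than $w_i$. It maximizes $u_i$, so $u_i(y)\ge\Vm_i\ge\bar v_i$. By \eqref{eq:avg}, $\bar p^\top y\ge\bar s_i-E_i$, and by \eqref{eq:spend}, $\bar p^\top\bar x_i\le\bar p^\top y+E$.
\end{proof}

\subsection{Searching the grid}

We use a vector-valued version of the standard bisection method for fixed points; compare \cite{CD,Todd}.

\begin{lemma}\label{lem:bisect}
Let $f:\{1,\dots,M\}^d\to\R^d$ satisfy $f_i(k)<0$ whenever $k_i=1$, and $f_i(k)>0$ whenever $k_i=M$. With $O(dM^{d-1}\log M)$ evaluations of $f$, we can find a convex combination of the values of $f$ at the corners of one unit cube that equals $0$. For rational values of bit-length at most $L$, the remaining work takes time $d!\,M^{d-1}\poly(d,L,\log M)$.
\end{lemma}
\begin{proof}
Extend $f$ piecewise linearly over the Freudenthal triangulation, which splits each unit cube into $d!$ simplices. Let $\xi=(\epsilon,\epsilon^2,\dots,\epsilon^d)$. Any given hyperplane misses $\xi$ for all small $\epsilon>0$. Hence, for all small $\epsilon$, the point $\xi$ avoids the images of all $(d-1)$-simplices. Likewise, the ray $\xi+\R_+e_1$ avoids the images of all $(d-2)$-simplices, and can meet the image of a $(d-1)$-simplex only transversally.

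For a box $B$ with integer corners, the Brouwer degree of $f$ on $B$ at $\xi$ is therefore defined. It is additive when $B$ is cut in two. Its parity is that of the number of $(d-1)$-simplices in $\partial B$ whose image meets the ray. Each such incidence is tested by solving a linear system and checking the signs of polynomials in $\epsilon$ as $\epsilon\downarrow0$. So the parity can be computed from the values of $f$ on $\partial B$.

The whole box has degree $1$. Indeed, by the sign conditions, the straight-line homotopy from $f$ to the map $k\mapsto k-\frac{M+1}2\one$ has no zero on the boundary. We repeatedly halve a longest side, and keep a half of odd degree. Each cut needs at most $M^{d-1}$ new values. After at most $d\lceil\log_2M\rceil$ cuts we reach a unit cube of odd degree. The image of this cube contains $\xi$ for all small $\epsilon$, and hence contains $0$. We find the combination by testing its $d!$ simplices.
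\end{proof}

\begin{theorem}\label{thm:main}
Consider a Fisher market with $n\ge2$ agents and regular utilities, and let $0<\sigma\le1/n$ and $0<\lambda\le1$. A $(\sigma,\lambda)$-approximate thrifty equilibrium can be found by solving $O(nM^{n-2}\log M)$ convex programs, with their multipliers, where
\[
M=O\Bigl(\sqrt{n/\sigma}\,\log\frac1{\sigma\lambda}\Bigr).
\]
For constrained PLC utilities with input size $L$, the total running time is $n!\,M^{n-2}\,\poly(L,\log\frac1{\sigma\lambda})$.
\end{theorem}
\begin{proof}
First compute the values $\Vm_i$. Let $H=\lceil\sqrt{12n/\sigma}\,\rceil$, $h=1/H$, and $R=\lceil\log_2(13/(\sigma\lambda^2))\rceil$. Let $\tau_1<\dots<\tau_M$ be the numbers $2^j(1+l/H)$ for integers $-R\le j<R$ and $0\le l<H$, together with $2^R$. Thus $M=2RH+1$ and $\tau_{k+1}\le(1+h)\tau_k$.

Put $d=n-1$. To evaluate $f$ at $k\in\{1,\dots,M\}^d$, compute a $0$-sample at $t=(\tau_{k_1},\dots,\tau_{k_d},1)$ by Lemma~\ref{lem:sample}, store it, and set
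\[
f_i(k)=g_i/\omega_i-g_n/\omega_n\qquad(i=1,\dots,d).
\]
Since $\sigma/2\le\omega_i\le3/2$, the bounds \eqref{eq:bounds} give $\frac23\lambda^2t_i\le g_i/\omega_i\le8t_i/\sigma$ for all $i$. By the choice of $R$, we get $f_i<0$ if $t_i=2^{-R}$, and $f_i>0$ if $t_i=2^R$. Lemma~\ref{lem:bisect} now finds samples at pairwise $h$-close points whose average charge is a positive multiple of $\omega$. Lemma~\ref{lem:average} turns them into the required equilibrium.

For constrained PLC utilities, \eqref{eq:P} is a convex quadratic program of size polynomial in $L$ and $\log\frac1{\sigma\lambda}$. It can be solved exactly in polynomial time \cite{KTK}, and the prices are then obtained by linear programming.
\end{proof}

\subsection{Utilities given by oracles}\label{sec:oracle}

We use the following guarantee for the center of gravity method \cite[Theorem 2.1]{Bubeck}. Let $\Phi$ be a convex function on a convex body in $\R^D$, with values in $[0,B]$. After $O(D\log(B/\epsilon))$ evaluations of $\Phi$ and a subgradient, the best evaluated point is $\epsilon$-optimal.

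\begin{theorem}\label{thm:query-upper}
For fixed $n\ge2$ and $\sigma\le1/n$, a $\sigma$-approximate thrifty equilibrium can be found with $O\bigl(m\,\sigma^{-(n-2)/2}\log^n(1/\sigma)\bigr)$ first-order queries.
\end{theorem}
\begin{proof}
Let $\lambda=\sigma/2$ and $\zeta=\sigma\lambda/24$. The proof of Theorem~\ref{thm:main} works with $\zeta$-samples as well. So it suffices to compute a $\zeta$-sample at a grid point $t$ with $O(m\log(1/\sigma))$ queries.

Query each $u_i$ at $0$ and at $\one$, which reveals $\Vm_i=u_i(\one)$. Run the center of gravity method on $\Phi(x)=\frac12\sum_it_i(a_i-u_i(x_i))^2$ over the set of allocations, with $B=2\sum_it_i$ and $\epsilon=\frac12\zeta^2\min_it_i$. Let $x$ be the best evaluated point.

Let $\hat u_i\ge u_i$ be the minimum of all the tangent planes of $u_i$ obtained. It is regular, and its maximum on $[0,1]^m$ is $\Vm_i$, because the supergradient at $\one$ is nonnegative. The functions $\hat u_i$ are consistent with all oracle answers. Hence $x$ is also $\epsilon$-optimal for the corresponding objective $\hat\Phi$, and $\hat u_i(x_i)=u_i(x_i)$.

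Without further queries, compute the $0$-sample $(\hat x,p,v,s)$ of Lemma~\ref{lem:sample} for the utilities $\hat u_i$. First-order optimality of $v$ gives
\[
\epsilon\ge\hat\Phi(x)-\hat\Phi(\hat x)\ge\frac12\sum_it_i(u_i(x_i)-v_i)^2,
\]
so $u_i(x_i)\ge v_i-\zeta$. Property (b) passes from $\hat u_i$ to $u_i$. Thus $(x,p,v,s)$ is a $\zeta$-sample.
\end{proof}

\section{Exact equilibrium for two agents}\label{sec:two}

For two agents the search is one-dimensional, and it can be finished exactly.

\begin{theorem}\label{thm:two}
In a Fisher market with two agents and regular constrained PLC utilities, a rational exact thrifty equilibrium can be computed in polynomial time.
\end{theorem}
\begin{proof}
Assume $W=1$. Call $(\theta,x,p)$ a \emph{solution} if $x$ is an allocation, $p\ge0$, and \eqref{eq:kkt} holds for $\alpha=(\theta,1-\theta)$, where $0<\theta<1$. Write $s_i=p^\top x_i$, $P=\sum_jp_j=s_1+s_2$, and $\phi=s_1-w_1P$.

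By \eqref{eq:kkt}, we have $s_i\le\alpha_i$. Moreover, $x_i$ is a best bundle of cost at most $s_i$, and a cheapest bundle of utility at least $u_i(x_i)$. So a solution with $\phi=0$ gives a thrifty equilibrium, with prices $p/P$ if $P>0$ and with zero prices otherwise.

We first deal with satiation. By Hoffman's error bound \cite{Hoffman,Schrijver}, applied to the linear system describing $u_i(y)\ge v$, there is a computable $R\ge1$ of polynomial bit-length with the following property. If $u_i(x_i)$ is finite and not the maximum of $u_i$ on $\R^m_+$, then some $y$ has $u_i(y)>u_i(x_i)$ and $\|y-x_i\|_\infty\le R\,(u_i(y)-u_i(x_i))$. By \eqref{eq:kkt}, it follows that $x_i$ maximizes $u_i$ whenever $\alpha_i>RP$.

Compute a solution at $\theta_0=\min\{w_1,w_2\}/(4R)$. If $\phi>0$, then $P<s_1/w_1\le1/(4R)$, so $x_2$ maximizes $u_2$. Scale $p$ so that $s_1=w_1$. Then $s_2<w_2$, and we have a thrifty equilibrium. The case $\phi<0$ at $1-\theta_0$ is symmetric. So we may assume that we have solutions $(\theta^-,x^-,p^-)$ with $\phi<0$ and $(\theta^+,x^+,p^+)$ with $\phi>0$, where $\theta^-<\theta^+$. We bisect the interval $[\theta^-,\theta^+]$, maintaining this property and stopping if we meet $\phi=0$.

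The optimal welfare is a convex piecewise linear function of $\theta$. Its breakpoints are rationals with denominators at most some $R'$ of polynomial bit-length. Once the interval is shorter than $1/R'^2$, it contains at most one such rational. We find it by continued fractions \cite{Schrijver}, and split there too. Now the welfare is affine on the interval. Hence an allocation $x^\circ$ that is optimal at the midpoint is optimal at both ends, and
\[
(\theta^-,x^-,p^-),\quad(\theta^-,x^\circ,p^-),\quad(\theta^+,x^\circ,p^+),\quad(\theta^+,x^+,p^+)
\]
are all solutions. The conditions \eqref{eq:kkt} are convex in $x$ for fixed $(\theta,p)$, and convex in $(\theta,p)$ for fixed $x$. So the three segments joining consecutive triples consist of solutions, and $\phi$ is affine on each. We obtain $\phi=0$ on one of them by solving a linear equation.
\end{proof}

\section{Lower bounds}\label{sec:lower}

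\subsection{From fixed points to markets}

Let $d\ge2$, $K\ge0$, and $m=2d+K+1$. The items are numbered $0,\dots,m-1$. For $i=1,\dots,d$, we call $i$ an \emph{input} item and $d+i$ an \emph{output} item. The last $K$ items are \emph{gates}. Let $L_1$ consist of item $1$ and the gates, and let $L_i=\{i\}$ for $i=2,\dots,d$. For $q\in\R^m$, define
\[
z(q)=(q_i-2)_{i=1}^d,\qquad y(q)=(3-q_{d+i})_{i=1}^d,\qquad\nu(q)=q_1-\min_{j\in L_1}q_j\ \ge0 .
\]

\begin{defi}\label{def:enc}
Let $\rho,\eta\in(0,1]$ and $F:[0,\rho]^d\to[0,\rho]^d$. An \emph{$\eta$-encoding} of $F$ is a compact convex set $Q\subseteq\R^m$ and a continuous convex function $\Gamma:Q\to[0,1]$ such that:
\begin{enumerate}[(i),itemsep=0pt]
\item every $q\in Q$ has $\sum_jq_j=5m$, $z(q)\in[0,\rho]^d$, and $1\le q_j\le4$ for $j\ge1$;
\item for every $z\in[0,\rho]^d$ there is $q^z\in Q$ with $z(q^z)=z$ and $\nu(q^z)=0$, such that
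\[
\Gamma(q)+\nu(q)\ge\Gamma(q^z)+\eta\,\|y(q)-F(z)\|_\infty\qquad\text{for all $q\in Q$ with $z(q)=z$.}
\]
\end{enumerate}
\end{defi}

Given an encoding and $\kappa>0$, we build a market with agents $0,1,\dots,d$. Let $\delta=1/(20d)$. Let $b\in\R^m$ equal $\delta$ on the input and output items and $0$ elsewhere, and put $\Psi(q)=q^\top b+\kappa\Gamma(q)$. The utilities and budgets are
\begin{equation}\label{eq:market}
\begin{aligned}
u_0(x_0)&=\min_{q\in Q}\bigl\{q^\top x_0+\Psi(q)\bigr\}-\min_{q\in Q}\Psi(q),&\qquad w_0&=5m-\tfrac14,\\
u_i(x_i)&=\sum_{j\in L_i}x_{ij}+10\min\{x_{i,d+i},\delta\},&w_i&=5\delta\qquad(i=1,\dots,d).
\end{aligned}
\end{equation}
These utilities are finite, regular, and nondecreasing. We have $W=5m$ and $u_i(\one)\le5m$ for all $i$. To meet our normalization, the actual market uses the utilities $u_i/(5m)$. Thus, in terms of \eqref{eq:market}, a $\sigma$-approximate equilibrium has error $\epsilon=5m\sigma$ in each condition.

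\begin{lemma}\label{lem:reduction}
There is an absolute constant $c$ with the following property. If $\kappa\le m^{-c}$ and $\sigma\le\kappa^2\eta$, then for every $\sigma$-approximate equilibrium $(x,p)$ there is $z\in[0,\rho]^d$ with
\[
\max_{1\le i\le d}|p_i-2-z_i|\le m^c\sigma\qquad\text{and}\qquad\|F(z)-z\|_2^2\le m^c\kappa .
\]
\end{lemma}
\begin{proof}
In this proof, $O(\cdot)$ denotes a quantity bounded in absolute value by its argument times a fixed polynomial in $m$. Taking $c$ large, we may assume that $\kappa$ and $\epsilon$ are below any fixed inverse polynomial in $m$. Let $D=\one-x_0$ and $P=\sum_jp_j$.

\emph{Step 1: rough bounds.} All $q\in Q$ satisfy $q\ge\one$, so the utility of agent $0$ for a bundle is at least the sum of its entries. She could spend everything on item $j$, and $V_0(p)\le u_0(\one)+\epsilon=5m+\epsilon$. Hence $p_j\ge w_0/(5m+\epsilon)\ge0.9$ for all $j$.

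The budget and clearing conditions give $P\le5m+O(\epsilon)$. Each agent has an item whose marginal utility is always at least $1$, so she leaves at most $P\epsilon$ unspent. Therefore
\begin{equation}\label{eq:rough}
p^\top x_i=w_i+O(\epsilon)\ \ \forall i,\qquad P=5m+O(\epsilon).
\end{equation}
Finally, $p^\top D\le\frac14+O(\epsilon)$, and so $x_0\ge\frac12\one$.

\emph{Step 2: agent $0$.} By the minimax theorem, $V_0(p)=\min_{q\in Q}\{w_0\max_j(q_j/p_j)+\Psi(q)\}-\min\Psi$. Fix a minimizer $q$, and let $\beta=\max_jq_j/p_j$. Then $q\le\beta p$, and $\beta\le V_0(p)/w_0\le2$. We have
\[
\beta w_0+\Psi(q)-\epsilon\le\min_{q'\in Q}\{q'^\top x_0+\Psi(q')\}\le q^\top x_0+\Psi(q)\le\beta p^\top x_0+\Psi(q)\le\beta w_0+\Psi(q)+2\epsilon .
\]
So each inequality holds with slack at most $3\epsilon$. The third one and $x_0\ge\frac12\one$ give $\|\beta p-q\|_1\le6\epsilon$. Since $\sum_jq_j=5m$, \eqref{eq:rough} implies $\beta=1+O(\epsilon)$, and so $\|p-q\|_1=O(\epsilon)$. Thus $z=z(q)$ satisfies the first claim. Since $(q'-q)^\top\one=0$, the second inequality gives
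\begin{equation}\label{eq:seller}
\kappa\Gamma(q)+(q'-q)^\top(D-b)\le\kappa\Gamma(q')+3\epsilon\qquad\forall q'\in Q .
\end{equation}

\emph{Step 3: the other agents.} Fix $i\ge1$ and let $\pi_i=\min_{j\in L_i}p_j$. By Step 2, $\pi_i\le3.1$ and $p_{d+i}\le4.1$. Agent $i$ can buy $\delta$ units of item $d+i$ and spend the rest at price $\pi_i$. Hence $u_i(x_i)\ge10\delta+(5\delta-\delta p_{d+i})/\pi_i-\epsilon$. Multiplying by $\pi_i$ and using $p^\top x_i\le5\delta+\epsilon$, we obtain
\[
\sum_{j\in L_i}(p_j-\pi_i)x_{ij}+\sum_{j\notin L_i\cup\{d+i\}}p_jx_{ij}+\Bigl[p_{d+i}(x_{i,d+i}-\delta)+10\pi_i(\delta-x_{i,d+i})^+\Bigr]\le O(\epsilon).
\]
The bracket is at least $0.9\,|x_{i,d+i}-\delta|$. So all three terms are nonnegative, and each is $O(\epsilon)$. Also, the unsold amount of every item is $O(\epsilon)$. It follows that $D_0=O(\epsilon)$, $D_{d+i}=\delta+O(\epsilon)$, and $D_j=x_{ij}+O(\epsilon)$ for $j\in L_i$.

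Let $T_i=\sum_{j\in L_i}D_j$. Let $\nu_1=\nu(q)$ and $\nu_i=0$ for $i\ge2$, so that $\pi_i=q_i-\nu_i+O(\epsilon)$. Together with \eqref{eq:rough}, the above gives
\begin{equation}\label{eq:buyer}
\sum_{j\in L_i}q_jD_j=(q_i-\nu_i)T_i+O(\epsilon)=5\delta-\delta q_{d+i}+O(\epsilon).
\end{equation}
As $q_i\le3$ and $q_{d+i}\le4$, we get $T_1\ge\delta/4\ge2\kappa$.

\emph{Step 4: the fixed point.} Apply \eqref{eq:seller} with $q'=q^{z'}$ for any $z'\in[0,\rho]^d$. Item $0$ and the output items contribute $O(\epsilon)$. Since $\nu(q')=0$, we have $\sum_{j\in L_i}q'_jD_j\ge q'_iT_i$. Using \eqref{eq:buyer}, we conclude that
\begin{equation}\label{eq:vi}
\kappa\Gamma(q)+2\kappa\nu(q)+\sum_{i=1}^d(z'_i-z_i)(T_i-\delta)\le\kappa\Gamma(q^{z'})+O(\epsilon).
\end{equation}
First take $z'=z$. By Definition~\ref{def:enc}(ii), $\kappa\eta\|y(q)-F(z)\|_\infty+\kappa\nu(q)\le O(\epsilon)$. Since $\sigma\le\kappa^2\eta$, both $\|y(q)-F(z)\|_\infty$ and $\nu(q)$ are $O(\kappa)$. Now \eqref{eq:buyer} yields
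\[
q_i(T_i-\delta)=\delta(5-q_{d+i}-q_i)+O(\kappa)=\delta(F_i(z)-z_i)+O(\kappa).
\]
Finally, take $z'=F(z)$ in \eqref{eq:vi}. As $0\le\Gamma\le1$ and $2\le q_i\le3$, we get $\frac\delta3\|F(z)-z\|_2^2\le O(\kappa)$.
\end{proof}

\subsection{PPAD-hardness for three agents}

Mehta \cite{Mehta} proved that the following problem is PPAD-hard. Given a circuit computing a function $\hat F:[0,1]^2\to[0,1]^2$ by means of rational constants, addition, maximum, and multiplication by rational constants, find a fixed point of $\hat F$. Padding with zero coordinates gives the same for every fixed dimension $d\ge2$.

Using $\max\{a,a'\}=a+(a'-a)^+$ and substituting out the linear gates, we write the circuit as
\begin{equation}\label{eq:circuit}
t_k=\ell_k(z,t_1,\dots,t_{k-1})^+\quad(k=1,\dots,K),\qquad\hat F_i(z)=t_{K-d+i}\quad(i=1,\dots,d),
\end{equation}
where the $\ell_k$ are affine with coefficients of polynomial bit-length.

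\begin{lemma}\label{lem:circuit}
For fixed $d$, we can compute in polynomial time numbers $\rho,\eta$ and an $\eta$-encoding of $F(z)=\rho\hat F(z/\rho)$, such that $u_0$ in \eqref{eq:market} is the minimum of polynomially many explicit affine functions with nonnegative coefficients.
\end{lemma}
\begin{proof}
Multiply the constant terms of the $\ell_k$ by $\rho$, so that \eqref{eq:circuit} computes $F$. For $i=1,\dots,d$, add the linear form $\ell_{K+i}=t_{K-d+i}$. On the hyperplane $\sum_jq_j=5m$, use the affine coordinates
\[
z=z(q),\qquad t_k=q_{2d+k}-q_1\quad(k\le K),\qquad t_{K+i}=y_i(q)\quad(i\le d).
\]
Define the residuals $s_k=t_k-\ell_k(z,t_1,\dots,t_{k-1})$ for $k\le K+d$. By triangularity, $(z,s)$ is also a system of affine coordinates.

Let $q^z$ be the point at which $t$ is the correct evaluation of the circuit on $z$, with $t_{K+i}=F_i(z)$. All its $t_k$ are nonnegative, so $\nu(q^z)=0$. There is a computable $B\ge1$ of polynomial bit-length, independent of $\rho$, such that $\|s(q^z)\|_1\le\rho B$ for all $z\in[0,\rho]^d$. Let
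\[
Q=\{q:\ z\in[0,\rho]^d,\ \|s\|_1\le\rho B\},\qquad\Gamma(q)=\sum_{k=1}^{K+d}\theta^k|s_k|,\qquad\theta=\frac1{4A},
\]
where $A\ge1$ bounds the absolute values of the coefficients of the $t$-variables in the $\ell_k$. In the coordinates $(z,t)$, the set $Q$ is $\rho$ times a fixed polytope. So we can choose $\rho\le1/B$ of polynomial bit-length such that $|t_k|\le1$ on $Q$. Then Definition~\ref{def:enc}(i) holds, and $0\le\Gamma\le1$.

To prove (ii), let $q\in Q$ have $z(q)=z$. Mark the values at $q^z$ by stars, and let $e_k=|t_k-t^*_k|$. We claim that
\[
|t_k-\ell^*_k|\ge|s^*_k|+e_k-2\nu(q).
\]
If $\ell^*_k\ge0$, then $t^*_k=\ell^*_k$ and $s^*_k=0$, so this is clear. If $\ell^*_k<0$, then $k\le K$ and $t^*_k=0$. In that case $|t_k-\ell^*_k|\ge t_k+|s^*_k|$, and $t_k\ge|t_k|-2\nu(q)$ because $t_k\ge-\nu(q)$.

The claim gives $|s_k|-|s^*_k|\ge e_k-2\nu(q)-A\sum_{j<k}e_j$. Multiply by $\theta^k$ and sum. Since $A\sum_{k>j}\theta^k\le\theta^j/3$ and $\sum_k\theta^k\le1/3$, we get
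\[
\Gamma(q)-\Gamma(q^z)\ge\frac23\sum_k\theta^ke_k-\nu(q).
\]
As $e_{K+i}=|y_i(q)-F_i(z)|$, this is (ii) with $\eta=\theta^{K+d}/2$.

Finally, $\Psi$ is affine on each part of $Q$ where the signs of the $s_k$ are fixed. Each such part is the product of a cube and a simplex. At its vertices, $z\in\{0,\rho\}^d$, and $s$ is either zero or has a single nonzero entry $\pm\rho B$. Hence the minimum defining $u_0$ may be restricted to these $2^d(2K+2d+1)$ points $q$. Each gives an affine function with coefficient vector $q\ge\one$ and constant term $\Psi(q)-\min\Psi\ge0$.
\end{proof}

\begin{theorem}\label{thm:ppad}
For every fixed $n\ge3$, it is PPAD-hard to compute a $\sigma$-approximate equilibrium of a Fisher market with $n$ agents and PLC utilities, where $\sigma$ is given in binary. This holds even if all utilities but one have only two affine pieces. It is also PPAD-hard to compute the prices of an exact equilibrium to polynomially many bits.
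\end{theorem}
\begin{proof}
Let $d=n-1$. Build the market \eqref{eq:market} from Lemma~\ref{lem:circuit}, and set $\sigma=\kappa^2\eta$. Given the equilibrium prices up to additive error $\sigma$, let $\hat z$ be the projection of $((p_i-2)/\rho)_{i=1}^d$ onto $[0,1]^d$. The Lipschitz constant of $\hat F$ has polynomial bit-length. So by Lemma~\ref{lem:reduction}, for any prescribed polynomially bounded $N$, a suitable $\kappa$ of polynomial bit-length ensures $\|\hat F(\hat z)-\hat z\|_\infty\le2^{-N}$.

We finish with the standard rounding argument \cite{EY}. Fixing the signs of the $\ell_k$ to their weak signs at $\hat z$ defines a polytope in $[0,1]^d$ on which $\hat F$ is affine. Minimizing $\|\hat F(z)-z\|_\infty$ over it is a linear program, whose size is polynomial in the size of the circuit and independent of $N$. Its value is at most $2^{-N}$, and hence is $0$ if $N$ is a large enough polynomial. Solving it gives an exact fixed point.
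\end{proof}

The theorem carries over to exchange markets. Give agent $i$ the endowment $(w_i/W)\one$. At prices scaled to sum to $W$, her income is $w_i$, so an exact or approximate exchange equilibrium is also one for the Fisher market.

\subsection{Optimality of the exponent}

A function $f$ from a subset of $\mathbb Z^d$ to $\{0,\pm e_1,\dots,\pm e_d\}$ is \emph{direction-preserving} if it never takes the values $e_i$ and $-e_i$ at two points at $\ell_\infty$-distance $1$. It is \emph{bounded} if $v+f(v)$ lies in the domain for every $v$ in the domain. A bounded direction-preserving function on $\{1,\dots,N\}^d$ always has a zero. Chen and Teng \cite{CT07} proved that, for fixed $d\ge2$, any randomized algorithm needs $\Omega(N^{d-1})$ evaluations of $f$ in expectation to find one.

\begin{theorem}\label{thm:query-lower}
Fix $n\ge3$. Any randomized algorithm that finds a $\sigma$-approximate equilibrium with probability at least $2/3$ needs $\Omega(\sigma^{-(n-2)/2})$ first-order queries. This holds even for $m=2n-1$ items and $1$-Lipschitz utilities, all but one of which are known in advance.
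\end{theorem}
\begin{proof}
Let $d=n-1$, $K=0$, and $\rho=1$. Let $f$ be bounded and direction-preserving on $\{N+1,\dots,2N\}^d$. Extend it to $\{0,\dots,3N\}^d$ as follows. For a new point $v$, take the first $i$ with $v_i\notin[N+1,2N]$. Set $f(v)=e_i$ if $v_i\le N$, and $f(v)=-e_i$ otherwise. Then
\begin{equation}\label{eq:inward}
f_i(v)\ge0\ \text{ if }v_i\le N+1,\qquad f_i(v)\le0\ \text{ if }v_i\ge2N .
\end{equation}
Hence the extension is direction-preserving, and it has no new zeros.

\emph{The encoding.} Let $h=1/(3N)$. Let $\psi(s)=1-3s^2+2|s|^3$ for $|s|\le1$, and $\psi(s)=0$ otherwise. The integer translates of $\psi$ sum to $1$. For $z\in[0,1]^d$, define
\[
F(z)=z+\frac13\sum_vf(v)\prod_{i=1}^d\psi(z_i/h-v_i).
\]
The sum is a convex combination of the values of $f$ at the corners of a grid cell containing $z/h$. By \eqref{eq:inward}, $F$ maps $[0,1]^d$ to itself. If no corner of the cell is a zero of $f$, then no cancellation occurs in the sum. In that case $\|F(z)-z\|_1=1/3$, and so $\|F(z)-z\|_2^2\ge1/(9d)$.

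Each $\nabla F_i$ is $(c_d/h^2)$-Lipschitz, for a constant $c_d\ge1$ depending only on $d$. Let $Q$ be the set of $q$ with $\sum_jq_j=5m$ and $z(q),y(q)\in[0,1]^d$. In the coordinates $(z,y)$, put
\[
\Gamma=\frac{\|z\|_2^2}{2d}+\eta\,\|y-F(z)\|_1,\qquad\eta=\frac{h^2}{2d^2c_d}.
\]
This is the maximum, over all choices of signs, of the functions $\|z\|_2^2/(2d)+\eta\sum_i\pm(y_i-F_i(z))$. Each of these is convex by the choice of $\eta$. So $(Q,\Gamma)$ is an $\eta$-encoding of $F$, where $q^z$ is the point with $y=F(z)$. Consider the market \eqref{eq:market} with the constant $\kappa=m^{-c}/(10d)$. Its normalized utilities are $1$-Lipschitz, and only $u_0$ depends on $f$.

\emph{Simulating a query.} For a bundle $x_0$, we can write
\[
q^\top x_0+\Psi(q)=J_1(z)+J_2(y)+\kappa\eta\|y-F(z)\|_1 ,
\]
where $J_1$ and $J_2$ do not depend on $f$, and $J_1$ is $(\kappa/d)$-strongly convex. Let $z^\circ$ minimize $J_1$ on $[0,1]^d$. The last term lies in $[0,\kappa\eta d]$. Comparing a minimizer $(z,y)$ with $(z^\circ,y)$ therefore gives $\frac\kappa{2d}\|z-z^\circ\|_2^2\le\kappa\eta d$, so $\|z-z^\circ\|_2\le h$. On this ball, $F$ is determined by at most $5^d$ values of $f$. These values determine the minimum and all minimizers $q$, and each minimizer is a supergradient of $u_0$ at $x_0$. The constant $\min\Psi$ is the special case $x_0=0$. Thus each query can be answered with $O(1)$ evaluations of $f$.

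\emph{Conclusion.} Given a small $\sigma$, choose $N=\Theta(\sigma^{-1/2})$ so that $\sigma\le\kappa^2\eta$. By Lemma~\ref{lem:reduction}, a $\sigma$-approximate equilibrium locates, to within $\ell_\infty$-distance $h$, a point $z$ with $\|F(z)-z\|_2^2\le1/(10d)$. The cell of $z/h$ has a zero of $f$ at a corner, and we find it with $O(1)$ further evaluations. If we do not find a zero, we repeat the algorithm. By the theorem of Chen and Teng, the number of queries is $\Omega(N^{d-1})=\Omega(\sigma^{-(n-2)/2})$.
\end{proof}

\end{document}
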